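\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Rn}{{{\mathbb R}^n}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\capa}{Cap}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Area}{Area}

\title[Polarization and capacity]{Balls and disks minimize polarization for given capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Polarization tensor, Newtonian capacity, aperture, harmonic radius, Suita conjecture}
\subjclass[2020]{Primary 31B15. Secondary 35B50, 49Q10, 78A30}

\begin{document}

\begin{abstract}
Among compact sets in $\Rn$, $n \geq 3$, with a given polarization tensor, the ellipsoid is shown to have the largest Newtonian capacity. Consequently the ball has the least mean polarization among conductors of given capacity, which is the $n$-dimensional counterpart of Suita's conjecture. The disk has the least mean polarization among planar conductors of given capacity or given area, which confirms a bound proposed by Jaggard and Papas for the magnetic polarizability of apertures. All cases of equality are determined.
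\end{abstract}

\maketitle

\section{\bf Introduction}

Capacity measures how a conductor responds to being charged, and the polarization tensor measures how it responds to a uniform field. One expects a conductor of large capacity to be easy to polarize, with the round conductor resisting best. This paper proves that expectation, for arbitrary conductors and for flat ones, by comparing each conductor with an ellipsoid.

Throughout, $n \geq 3$. The Newtonian capacity $\capa(K)$ and the polarization tensor $P(K)$ of a compact set $K \subset \Rn$ are defined in Section~\ref{sec:defs}. They are normalized so that a ball of radius $r$ has capacity $r$ and tensor $r^n I$.

\subsection{Minimal polarization}
An \emph{ellipsoid} will be either solid or flat, a flat one being an $(n-1)$-dimensional ellipsoid in a hyperplane. We say $K$ is \emph{essentially} the ellipsoid $E$ if the two sets have the same equilibrium measure. Equivalently, $K$ contains the boundary of $E$ in $\Rn$ and $K \setminus E$ is polar.

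\begin{theorem}[Mean polarization is minimal for the ball] \label{th:ball}
If a compact set $K \subset \Rn$ has positive capacity then
\[
\frac{1}{n} \tr P(K) \geq \capa(K)^n .
\]
Equality holds if and only if $K$ is essentially a ball.
\end{theorem}

The bound can be close even when $K$ has corners. For the unit cube in $\R^3$, the computed values in \cite{HP13} give $(\tr P/3)^{1/3} \simeq 0.6619$ and $\capa \simeq 0.6607$.

A flat conductor cannot be polarized in the normal direction, and a stronger bound holds.

\begin{theorem}[Mean polarization of flat sets is minimal for the flat ball] \label{th:flat}
Let $K \subset \R^{n-1}$ be compact and let $D \subset \R^{n-1}$ be a closed ball. Regard both as sets in $\Rn$. If $\capa(K)=\capa(D)>0$ then
\[
\tr P(K) \geq \tr P(D) .
\]
Equality holds if and only if $K$ is the union of a translate of $D$ and a polar set.
\end{theorem}

\begin{corollary}[Plates and apertures] \label{co:aperture}
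If a compact set $K \subset \R^2$ has positive capacity in $\R^3$ then
\[
\frac{1}{2} \tr P(K) \geq \frac{\pi^2}{6} \capa(K)^3 \geq \frac{4}{3\pi} \left( \frac{\Area(K)}{\pi} \right)^{\! 3/2} .
\]
The first and last quantities are equal if and only if $K$ is the union of a disk and a polar set.
\end{corollary}

By Babinet's principle, the left side is a constant multiple of the mean magnetic polarizability of an aperture of shape $K$ in a conducting screen. Jaggard and Papas \cite{JP78} proposed in 1978, on heuristic grounds, that the circular aperture minimizes this quantity for given area. The corollary proves it, with no assumption of convexity or connectedness.

Both theorems come from the next one, which is the main result of the paper. Every compact set of positive capacity has an \emph{equivalent ellipsoid}, meaning an ellipsoid with the same polarization tensor. It is unique up to translation (Section~\ref{sec:ellipsoids}).

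\begin{theorem}[Capacity is maximal for the equivalent ellipsoid] \label{th:ellipsoid}
If a compact set $K \subset \Rn$ has positive capacity and $E$ is its equivalent ellipsoid, then
\[
\capa(K) \leq \capa(E) .
\]
Equality holds if and only if $K$ is essentially a translate of $E$.
\end{theorem}

The proof, in Sections~\ref{sec:J}--\ref{sec:mainproof}, resembles in outline the method by which Clark and Laugesen \cite{CL24} minimized moments of equilibrium measure. They place a flat set in a space of one more dimension, apply an operator $J$ that integrates over slices and commutes with the Laplacian, determine the behavior at infinity, and finish with a minimum principle. Our operator, also written $J$, integrates over equipotential surfaces in place of horizontal slices. Here the commutation relation removes the curvature term from the second variation of polarization.

Inversion in a sphere turns Theorem~\ref{th:ball} into a pointwise statement. Write the Green function of a bounded domain $\Omega \subset \Rn$ as $|x-y|^{2-n}-R(x,y)$. The \emph{harmonic radius} of $\Omega$ at $x$ is $r(x)=R(x,x)^{-1/(n-2)}$.

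\begin{corollary}[Suita inequality in $n$ dimensions] \label{co:suita}
On every bounded domain in $\Rn$, the function $U=r^{1-n/2}$ satisfies
\[
\Delta U \geq n(n-2) \, U^{(n+2)/(n-2)} .
\]
That is, the metric $r^{-2}|dx|^2$ has scalar curvature at most $-4n(n-1)$, its value on a ball.
\end{corollary}

Thus $U$ lies below the maximal solution of the Loewner--Nirenberg equation \cite{LN74}. In the terminology of Bandle and Flucher \cite{BF96}, the harmonic radius is everywhere at least as large as the hyperbolic radius.

\subsection{Definitions of capacity and polarization} \label{sec:defs}
Standard facts about these quantities are collected in Appendix~\ref{sec:background}. Write $\sigma=|{\mathbb S}^{n-1}|$. For a compact set $K \subset \Rn$ let
\[
\tau(K) = \frac{1}{n-2} \min_\mu \int_K \! \int_K |x-y|^{2-n} \, d\mu(x) d\mu(y) ,
\]
where $\mu$ ranges over probability measures on $K$. The \textbf{capacity} is
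\[
\capa(K)=\big( (n-2)\tau(K) \big)^{-1/(n-2)} .
\]
When the capacity is positive, the minimizer $\mu$ is unique and is called the equilibrium measure. The \textbf{equilibrium potential} is
\[
u(x) = \frac{1}{n-2} \int_K |x-y|^{2-n} \, d\mu(y) ,
\]
and the \textbf{centroid} of $K$ is $\int_K x \, d\mu$.

The \textbf{polarization tensor} is the symmetric matrix defined by
\[
\xi \cdot P(K) \xi = \frac{1}{\sigma} \inf_\varphi \int_\Rn |\nabla \varphi|^2 \, dx , \qquad \xi \in \Rn ,
\]
where $\varphi \in C_c^\infty(\Rn)$ and $\varphi(x)-\xi \cdot x$ equals a single constant on some neighborhood of $K$. Physically, the components of $K$ are wired together and carry no net charge, and $P(K)\xi$ is the dipole moment induced by the field $\xi$.

We write $\preceq$ and $\prec$ for the usual orderings of symmetric matrices. The tensor is translation invariant and increases with the set, and $P(sK)=s^n P(K)$ for $s>0$.

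\subsection{Prior work on polarization}
The comparison of polarization with volume and capacity goes back to Schiffer and Szeg\H{o} \cite{SS49} and P\'olya and Szeg\H{o} \cite{PS51}. Their mean polarization $P_m$ for a solid of volume $V$ in $\R^3$ satisfies $P_m+V=(4\pi/3) \tr P$. Schiffer \cite{S57} proved $P_m \geq 2V$. Theorem~\ref{th:ball} and the classical capacity--volume inequality refine his result to
\[
P_m+V \geq 4\pi \capa(K)^3 \geq 3V .
\]

The Hashin--Shtrikman trace bound for polarization tensors, due to Lipton \cite{L93}, says in our language that the equivalent ellipsoid has at least the volume of $K$. Kang and Milton \cite{KM08} characterized ellipsoids by equality in bounds of this type. Theorem~\ref{th:ellipsoid} is the counterpart for capacity. Volume bounds give no information about plates, and we know of no earlier proof of the inequalities above for any $n \geq 3$.

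A different sharp upper bound on the capacity of a plate, in terms of its logarithmic capacity, was conjectured by P\'olya and Szeg\H{o}. See \cite{CL26} for that problem and Deng \cite{D26} for a recent proof. We do not use it.

\subsection{Literature on Suita's conjecture and on second variations}
Suita \cite{S72} conjectured that the logarithmic capacity metric of a Riemann surface has curvature at most $-4$. For planar domains this is the $2$-dimensional version of Corollary~\ref{co:suita}. It was proved by B\l ocki \cite{B13} for such domains and by Guan and Zhou \cite{GZ15} in general, through $L^2$ estimates for $\bar\partial$.

Two ideas are borrowed below. The first is to prove convexity along the level sets of the Green function and then pass to the pole. It comes from the proof of Suita's conjecture by Berndtsson and Lempert \cite{BL16}, which is related to work of Maitani and Yamaguchi \cite{MY04}. Convexity of domain functionals along level surfaces of harmonic functions appears much earlier in Garabedian and Schiffer \cite{GS53}. The second idea is to correct a gradient by a divergence-free field, as in the translation method of Murat--Tartar and Lurie--Cherkaev \cite[Chapter 24]{M02}. That device takes the place of the complex structure.

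\section{\bf Ellipsoids} \label{sec:ellipsoids}

Let $m=n$ or $m=n-1$. For a positive definite $m \times m$ matrix $Y$, let $E(Y)$ be the image under $Y^{1/2}$ of the closed unit ball in $\R^m \subset \Rn$. Put $w(\lambda)=\lambda^{(m-n)/2} \det(Y+\lambda I)^{-1/2}$ and
\begin{equation} \label{eq:tauZ}
\tau(Y) = \frac{1}{2} \int_0^\infty w \, d\lambda , \qquad Z(Y) = \frac{n}{2} \int_0^\infty (Y+\lambda I)^{-1} w \, d\lambda = -2n \nabla \tau(Y) .
\end{equation}
By the classical formulas in Appendix~\ref{sec:background}, $\tau(E(Y))=\tau(Y)$. The tensor $P(E(Y))$ equals $Z(Y)^{-1}$ on $\R^m$, and vanishes in the normal direction if $m=n-1$.

After a rotation, $Y$ is diagonal with entries $y_i$. Write $r_i=1/(y_i+\lambda)$. The second differential of $\tau$ in the direction of a symmetric matrix $S$ is
\begin{equation} \label{eq:hess}
d^2\tau(S,S) = \frac{1}{8} \int_0^\infty \Big\{ \Big( \sum_i r_i S_{ii} \Big)^2 + 2 \sum_{i,j} r_i r_j S_{ij}^2 \Big\} w \, d\lambda .
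\end{equation}

\begin{lemma}[Energy as a function of polarization] \label{le:Psi}
The map $Y \mapsto Z(Y)$ is a diffeomorphism of the positive definite $m \times m$ matrices onto themselves. The function $\Psi$ defined by $\Psi(Z(Y))=\tau(Y)$ has differential
\begin{equation} \label{eq:dPsi}
d\Psi(H) = \tr (YH)/n^2 .
\end{equation}
In particular, $\Psi$ is increasing with respect to $\preceq$.
\end{lemma}
\begin{proof}
The Hessian \eqref{eq:hess} is positive definite, so the map is injective with invertible derivative. For surjectivity it suffices to reach each diagonal matrix with entries $Z_i>0$. The function $2n\tau(y)+\sum y_i Z_i$ is lower semicontinuous and coercive on $[0,\infty)^m$, so it has a minimum point. No coordinate of that point vanishes, since the partial derivative in such a coordinate would be $-\infty$. Hence the gradient vanishes there, as required.

Since $\tau$ is homogeneous of degree $1-n/2$, we have $\tr(YZ)=n(n-2)\tau$. Differentiating and using $\tr(Z \, dY)=-2n \, d\tau$ gives $\tr(Y \, dZ)=n^2 d\tau$.
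\end{proof}

A set of positive capacity has a polarization tensor of rank $n$ or $n-1$ (Appendix~\ref{sec:background}). The lemma therefore provides its equivalent ellipsoid.

\begin{lemma}[Hessian inequality] \label{le:hessian}
Let $m=n$. At each positive definite $Z$, and for every symmetric $H$,
\[
\frac{1}{2} \, d^2\Psi(H,H) + \frac{d\Psi(H^2)}{\tr Z} \leq 0 .
\]
\end{lemma}
\begin{proof}
Let $\varrho=\sum r_i$. Then $w'=-\varrho w/2$, so that $\int_0^\infty \varrho w \, d\lambda=2w(0)$ and $\tr Z=nw(0)$. By Cauchy--Schwarz, $(\sum r_i S_{ii})^2 \leq \varrho \sum r_i S_{ii}^2$. Also
\[
\int_0^\infty (\varrho r_i + 2r_i^2) w \, d\lambda = -2 \int_0^\infty (r_i w)' \, d\lambda = \frac{2w(0)}{y_i} .
\]
For $i \neq j$ we have $(y_i+y_j) r_i r_j \leq r_i+r_j \leq \varrho$, and so $\int_0^\infty r_i r_j w \, d\lambda \leq 2w(0)/(y_i+y_j)$. Inserting these estimates into \eqref{eq:hess} yields
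\[
d^2\tau(S,S) \leq \frac{w(0)}{4} \sum_{i,j} \frac{2}{y_i+y_j} \, S_{ij}^2 .
\]
Let ${\mathcal A}$ be the Hessian of $\tau$, regarded as an operator on symmetric matrices. Inverting the last inequality gives
\[
\tr (H {\mathcal A}^{-1} H) \geq \frac{4}{w(0)} \sum_{i,j} \frac{y_i+y_j}{2} H_{ij}^2 = \frac{4n}{\tr Z} \tr(YH^2) .
\]
Since $dZ=-2n {\mathcal A} \, dY$, differentiating \eqref{eq:dPsi} shows $d^2\Psi(H,H)=-\tr (H {\mathcal A}^{-1} H)/2n^3$. The lemma follows.
\end{proof}

\begin{lemma}[Averaging the tensor increases capacity] \label{le:average}
Let $P$ be a positive definite $m \times m$ matrix that is not a multiple of $I$. Put $\bar p=\tr P/m$ and $P_\theta=(1-\theta)P+\theta \bar p I$. Then $\Psi(P_\theta^{-1})$ is strictly decreasing for $0 \leq \theta \leq 1$.
\end{lemma}
\begin{proof}
Consider an ellipsoid with semiaxes $a_i=\sqrt{y_i}$, and suppose $a_i>a_j$. Clearly $Z_i<Z_j$. We claim that $a_i Z_i<a_j Z_j$ too. Write $w=(r_i r_j)^{1/2} w_0$, where $w_0$ is strictly decreasing because $n \geq 3$. Then
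\[
a_i Z_i - a_j Z_j = \frac{n}{2} (a_i-a_j) \int_0^\infty (\lambda-a_i a_j) (r_i r_j)^{3/2} w_0 \, d\lambda .
\]
The function $(\lambda-a_i a_j) (r_i r_j)^{3/2}$ has integral zero, since it is a multiple of the derivative of $(\lambda+a_i a_j)(r_i r_j)^{1/2}$, which equals $1$ at both ends. It changes sign once, from negative to positive. Hence its integral against $w_0$ is negative, proving the claim.

Now let $p_i$ be the eigenvalues of $P$, and apply the claim to the ellipsoid with tensor $P_\theta$, $\theta<1$. The numbers $(a_i Z_i)^2$ are ordered strictly oppositely to the $p_i$. Since $\sum (\bar p-p_i)=0$, formula \eqref{eq:dPsi} and Chebyshev's sum inequality give
\[
\frac{d}{d\theta} \Psi(P_\theta^{-1}) = -\frac{1}{n^2} \sum_i (a_i Z_i)^2 (\bar p-p_i) < 0 . \qedhere
\]
\end{proof}

\section{\bf Integral operator $J$} \label{sec:J}

In this section and the next, $K$ is a \emph{smooth body}, meaning the closure of a bounded open set with smooth boundary, and its centroid is at the origin. The potential $u$ is then continuous, with maximum value $t_0=\tau(K)$. For $0<t \leq t_0$ define
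\[
K_t = \{ u \geq t \} , \qquad \Omega_t = \{ u<t \} , \qquad \Sigma_t = \partial \Omega_t .
\]
The set $\Omega_t$ is connected, since the minimum principle rules out bounded components. It is regular for the Dirichlet problem, with barrier $t-u$. The equilibrium potential of $K_t$ is $\min(u,t)$. Hence $\tau(K_t)=t$, and the centroid of $K_t$ is the origin.

Because $u$ is real analytic off $K$, its critical values are isolated in $(0,t_0)$; see \cite{SS72}. The other values in that interval are called \emph{regular}. For regular $t$, let $\nu=-\nabla u/|\nabla u|$ be the normal on $\Sigma_t$ pointing into $\Omega_t$, and let $d\mu_t=\sigma^{-1} |\nabla u| \, dS$, which is the equilibrium measure of $K_t$. Define
\[
(Jg)(t) = \int_{\Sigma_t} g \, d\mu_t , \qquad \partial_u g = \frac{\nabla u \cdot \nabla g}{|\nabla u|^2} .
\]

\begin{lemma}[Commutation relation] \label{le:commute}
On an interval of regular values, if $g$ is smooth in the corresponding closed shell then
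\[
(Jg)' = J(\partial_u g) , \qquad (Jg)'' = J \big( |\nabla u|^{-2} \Delta g \big) .
\]
\end{lemma}
\begin{proof}
Apply the divergence theorem in the shell $\{ a<u<b \}$ to the fields $g \nabla u$ and $\nabla g$. Since $\Delta u=0$, we get
\[
\big[ Jg \big]_a^b = \frac{1}{\sigma} \int_{\{a<u<b\}} \nabla g \cdot \nabla u \, dx , \qquad \big[ J(\partial_u g) \big]_a^b = \frac{1}{\sigma} \int_{\{a<u<b\}} \Delta g \, dx .
\]
By the coarea formula, $\sigma^{-1} \int_{\{a<u<b\}} G \, dx=\int_a^b J(|\nabla u|^{-2} G) \, dt$ for continuous $G$. Now differentiate with respect to $b$.
\end{proof}

For a general family of surfaces, the next expansion would contain a $\delta^2$ term involving mean curvature.

\begin{lemma}[Energy in a thin shell] \label{le:shell}
Let $t$ be regular. If $g$ is harmonic in $\Omega_t$, smooth up to $\Sigma_t$, and zero on $\Sigma_t$, then as $\delta \to 0+$,
\[
\frac{1}{\sigma} \int_{\{t-\delta<u<t\}} |\nabla g|^2 \, dx = \delta \int_{\Sigma_t} (\partial_u g)^2 \, d\mu_t + O(\delta^3) .
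\]
\end{lemma}
\begin{proof}
The left side is the integral over $(t-\delta,t)$ of the smooth function $e=J(|\nabla g|^2/|\nabla u|^2)$. The tangential gradient of $g$ on $\Sigma_{t-\delta}$ is $O(\delta)$, so $e=J((\partial_u g)^2)+O(\delta^2)$ at $t-\delta$. This identifies $e(t)$, and shows that
\[
e'(t) = 2 J(\partial_u g \, \partial_u^2 g)(t) .
\]
On the other hand $\Delta g^2=2|\nabla g|^2$, so the commutation relation gives $e=\frac12 (Jg^2)''$. Since $g=0$ on $\Sigma_t$,
\[
e'(t) = \tfrac12 J(\partial_u^3 g^2)(t) = 3 J(\partial_u g \, \partial_u^2 g)(t) .
\]
The two formulas force $e'(t)=0$.
\end{proof}

\section{\bf Concavity along the equipotentials} \label{sec:concavity}

Write $P(t)=P(K_t)$, which is positive definite, and $Z(t)=P(t)^{-1}$. Taking $m=n$ in the definition of $\Psi$, let
\[
f(t) = \Psi(Z(t)) , \qquad 0<t \leq t_0 .
\]
Thus $f(t)$ is the value of $\tau$ on the equivalent ellipsoid of $K_t$, whereas $t$ is its value on $K_t$ itself.

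\begin{proposition} \label{pr:concave}
The function $f$ is continuous and concave, and $f(t) \leq t$. If $f$ is linear near a regular value $t$ and $K_t$ is connected, then $K_t$ is an ellipsoid.
\end{proposition}

The proof takes four steps. Let $\phi_t : \Rn \to \Rn$ be the continuous map that equals $x$ on $K_t$, is harmonic in $\Omega_t$, and vanishes at infinity. By Appendix~\ref{sec:background},
\begin{equation} \label{eq:dipole}
\phi_t(x) = \frac{P(t)x}{|x|^n} + O(|x|^{-n}) , \qquad \frac{1}{\sigma} \int_\Rn |\nabla (\xi \cdot \phi_t)|^2 \, dx = \xi \cdot P(t) \xi .
\end{equation}
Let $h_t=x-\phi_t$, which vanishes on $K_t$. For regular $t$ define, with derivatives taken from the side of $\Omega_t$,
\[
q_t = -\partial_u h_t = \frac{\partial_\nu h_t}{|\nabla u|} \quad \text{on } \Sigma_t , \qquad Q(t) = \int_{\Sigma_t} q_t q_t^{\mathsf T} \, d\mu_t .
\]
The matrix $Q(t)$ is positive definite. For if $\xi \cdot q_t \equiv 0$ then $\xi \cdot h_t$ has zero Cauchy data, hence vanishes on $\Omega_t$, and so $\xi=0$.

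\subsection*{Step 1: $P$ is continuous on $(0,t_0]$ and $C^1$ on $(0,t_0)$, with $P'=-Q$ at regular values}
Fix $a>0$ and a centered ball $B$ containing $K_{a/2}$. For $a \leq t \leq t_0$ the maps $h_t$ are uniformly bounded on $\partial B$, where $t-u \geq a/2$. The maximum principle gives
\[
|h_t| \leq C(t-u) \quad \text{in } B \cap \Omega_t .
\]
Hence $|q_t| \leq C$. Further, if $a \leq s<t$ then $|\phi_s-\phi_t| \leq C(t-s)$ on $K_s$, and therefore on all of $\Rn$. So the dipole coefficient $P(t)$ is Lipschitz on $[a,t_0]$.

Let $t$ be regular, fix $\xi$, and put $g=\xi \cdot h_t$ and $\gamma_\delta=\xi \cdot (\phi_{t-\delta}-\phi_t)$. The function $\gamma_\delta$ is zero on $K_t$, equals $g$ in the shell $\{ t-\delta \leq u<t \}$, and is harmonic in $\Omega_{t-\delta}$. Since it vanishes on $K_t$, it is orthogonal to $\xi \cdot \phi_t$ in the Dirichlet inner product. By \eqref{eq:dipole} and Lemma~\ref{le:shell},
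\begin{equation} \label{eq:increment}
\xi \cdot \big( P(t-\delta)-P(t) \big) \xi = \delta \, \xi \cdot Q(t) \xi + \frac{1}{\sigma} \int_{\Omega_{t-\delta}} |\nabla \gamma_\delta|^2 \, dx + O(\delta^3) .
\end{equation}
The last integral is $O(\delta^2)$ by Dirichlet's principle. A competitor is $\delta \chi g/(t-u)$, where $\chi$ is a fixed cutoff equal to $1$ near $\Sigma_t$; note that $g/(t-u)$ is smooth up to $\Sigma_t$. Thus the left derivative of $P$ at $t$ is $-Q(t)$.

Since $P$ is locally Lipschitz, it remains to show that $Q(t)$ has a limit as $t$ tends through regular values to any $t_* \in (0,t_0)$. The set $X$ of critical points on $\Sigma_{t_*}$ is compact and has Lebesgue measure zero. Take a cutoff $0 \leq \eta \leq 1$ that equals $1$ within distance $\e$ of $X$, vanishes beyond distance $2\e$, and has $|\nabla \eta| \leq C/\e$. (If $X$ is empty, take $\eta=0$.)

On the support of $1-\eta$ the surfaces $\Sigma_t$ converge smoothly. There the maps $h_t$ converge uniformly, and by Schauder estimates they are bounded in $C^2$ up to the boundary. Hence $\int (1-\eta) q_t q_t^{\mathsf T} \, d\mu_t$ converges as $t \to t_*$. The remaining part of $Q(t)$ is bounded by a constant times
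\[
\int_{\Sigma_t} \eta \, d\mu_t = \frac{1}{\sigma} \int_{\Omega_t} \nabla \eta \cdot \nabla u \, dx \leq C \, |\operatorname{supp} \eta| ,
\]
because $|\nabla u| \leq C\e$ on the support of $\eta$. This bound is uniform in $t$ and tends to $0$ with $\e$. So the limit of $Q$ exists.

\subsection*{Step 2: a divergence-free field with small energy}
Fix a regular value $t$, drop it from the notation for $P,Z,Q,q$, and write $T=\tr Z$. The matrices $TI-Z$ and $P-I/T$ are positive definite. Let $\psi=Z\phi_t$, which belongs to $H^1(\Rn)$.

\begin{lemma} \label{le:field}
For $\zeta \in \Rn$ there is a divergence-free field $F$ in $\Omega_t$, smooth up to $\Sigma_t$ and $O(|x|^{-n})$ at infinity, such that
\[
F \cdot \nu = |\nabla u| \, \zeta \cdot Zq \quad \text{on } \Sigma_t , \qquad \frac{1}{\sigma} \int_{\Omega_t} |F|^2 \, dx = \zeta \cdot M \zeta .
\]
Here $M$ is a positive definite matrix independent of $\zeta$, and
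\[
N := M^{-1} - (P-I/T) \succeq 0 .
\]
If $N=0$ then $\psi$ is curl-free.
\end{lemma}
\begin{proof}
Let $b=(TI-Z)^{-1}Z\zeta$, and define on all of $\Rn$
\[
W = (b \cdot \nabla)\psi - (\dv \psi) b , \qquad F = -\nabla(\zeta \cdot \psi) - W .
\]
The field $W$ is divergence-free in the sense of distributions, so $\dv F=0$ in $\Omega_t$. Inside $K_t$ we have $\psi=Zx$, and hence $F=-(Z\zeta+Zb-Tb)=0$. In $\Omega_t$, the same cancellation lets us write
\[
F = \nabla(\zeta \cdot k) + (b \cdot \nabla) k - (\dv k) b , \qquad k = Zh_t .
\]
On $\Sigma_t$ we have $k=0$, so that $\partial_j k=\nu_j \partial_\nu k$. The last two terms therefore have equal normal components, and $F \cdot \nu=\zeta \cdot \partial_\nu k$ as claimed.

By \eqref{eq:dipole}, $\sigma^{-1} \int_\Rn \nabla \psi_i \cdot \nabla \psi_j \, dx=Z_{ij}$. Since $F$ vanishes in $K_t$ and $W$ is orthogonal to gradients,
\[
\frac{1}{\sigma} \int_{\Omega_t} |F|^2 \, dx = \zeta \cdot Z \zeta + \frac{1}{\sigma} \int_\Rn |W|^2 \, dx .
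\]
This defines $M \succeq Z$. For real vectors $b,v,y$ one has the identity
\[
|(b \cdot y) v - (y \cdot v) b|^2 = |y|^2 \big( |b|^2 |v|^2 - (b \cdot v)^2 \big) - \operatorname{Gram}(b,v,y) ,
\]
where the Gram determinant is nonnegative. Apply it with $v$ equal to the real and imaginary parts of the Fourier transform $\widehat{\psi}(y)$. Plancherel's theorem gives
\[
\frac{1}{\sigma} \int_\Rn |W|^2 \, dx \leq |b|^2 T - b \cdot Zb = \zeta \cdot Z^2 (TI-Z)^{-1} \zeta .
\]
Hence $M \preceq Z+Z^2(TI-Z)^{-1}=(P-I/T)^{-1}$, which says $N \succeq 0$.

If $N=0$ then for almost every $y$ the Gram determinants vanish for $b=e_1,\dots,e_n$. Since $n \geq 3$, it follows that $\widehat{\psi}(y)$ is parallel to $y$, and so $\psi$ is curl-free.
\end{proof}

\subsection*{Step 3: a one-sided second derivative inequality}
We bound the integral in \eqref{eq:increment} from below. On $\Sigma_{t-\delta}$ the function $\gamma_\delta$ equals $g$, which is $\delta \, \xi \cdot q+O(\delta^2)$ with $q$ evaluated on the same field line. So the divergence theorem gives
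\[
\frac{1}{\sigma} \int_{\Omega_{t-\delta}} \nabla \gamma_\delta \cdot F \, dx = -\frac{1}{\sigma} \int_{\Sigma_{t-\delta}} g \, F \cdot \nu \, dS = -\delta \, \zeta \cdot ZQ\xi + O(\delta^2) .
\]
Expanding $|\nabla \gamma_\delta+\delta F|^2 \geq 0$, we find
\[
\frac{1}{\sigma} \int_{\Omega_{t-\delta}} |\nabla \gamma_\delta|^2 \, dx \geq \delta^2 \big( 2 \zeta \cdot ZQ\xi - \zeta \cdot M\zeta \big) + O(\delta^3) .
\]
Choose $\zeta=M^{-1}ZQ\xi$. The errors are uniform over unit vectors $\xi$, and so \eqref{eq:increment} becomes
\[
P(t-\delta) \succeq P + \delta Q + \delta^2 QZM^{-1}ZQ - C\delta^3 I .
\]
Invert this inequality and write $H=ZQZ=Z'(t)$. The coefficient of $\delta^2$ becomes $H(P-M^{-1})H$, and thus
\[
Z(t-\delta) \preceq Z - \delta H + \delta^2 \Big( \frac{H^2}{T} - HNH \Big) + C\delta^3 I .
\]
Now apply the increasing function $\Psi$ and expand to second order. By Lemma~\ref{le:hessian} and \eqref{eq:dPsi},
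\begin{equation} \label{eq:onesided}
f(t-\delta) \leq f(t) - \delta f'(t) - \frac{\delta^2}{n^2} \tr (YHNH) + O(\delta^3) ,
\end{equation}
where $Y$ is the matrix of the equivalent ellipsoid of $K_t$. Since $Y$ and $H$ are positive definite and $N \succeq 0$, the trace is nonnegative, and it vanishes only if $N=0$.

\subsection*{Step 4: the minimum principle and the behavior at infinity}
Suppose $[a,b]$ consists of regular values and $f'(a)<f'(b)$. For small $\e>0$, the continuous function $\e s-f'(s)$ attains its minimum over $[a,b]$ at a point $t>a$. Then $f'(t-s) \leq f'(t)-\e s$ for small $s>0$, and integration gives
\[
f(t-\delta) \geq f(t) - \delta f'(t) + \e \delta^2/2 .
\]
This contradicts \eqref{eq:onesided}. So $f'$ is nonincreasing between critical values. It is continuous across them by Step 1, and they are isolated. Hence $f$ is concave on $(0,t_0]$.

Write $t=\rho^{2-n}/(n-2)$. As $t \to 0$, the set $K_t$ lies between two centered balls with radii $\rho(1+o(1))$. Monotonicity of $P$ and of $\Psi$ then gives $f(t)/t \to 1$. By concavity, $f(t)/t$ is nonincreasing, and so $f(t) \leq t$.

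Finally, suppose $f$ is linear near a regular value $t$. Then $N=0$ by \eqref{eq:onesided}, and $\psi$ is curl-free. In $\Omega_t$ we get $\nabla \dv \psi=\Delta \psi=0$, so $\dv \psi$ equals its limit $0$ at infinity. In $K_t$ it equals $T$. Thus $\psi$ is a nonzero multiple of the gradient of the volume potential $\int_{K_t} |x-y|^{2-n} \, dy$. Since $\psi=Zx$ in $K_t$, that potential is a quadratic polynomial there. If $K_t$ is connected then it is an ellipsoid, by the converse of Newton's theorem stated in Appendix~\ref{sec:background}. Proposition~\ref{pr:concave} is proved.

\section{\bf Proof of Theorem~\ref{th:ellipsoid}} \label{sec:mainproof}

\subsection*{Proof of the inequality}
Take smooth bodies $K^j$ decreasing to $K$. Let $t_j=\tau(K^j) \leq \tau(K)$, and let $f_j$ be the function that Proposition~\ref{pr:concave} attaches to $K^j$. Filling the cavities of a set does not change its tensor, so $f_j(t_j)=\Psi(P(K^j)^{-1})$.

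Suppose $E'$ is a solid ellipsoid with $P(K) \prec P(E')$. Then $P(K^j) \prec P(E')$ for large $j$, and hence
\begin{equation} \label{eq:chain}
\tau(E') \leq f_j(t_j) \leq t_j \leq \tau(K) .
\end{equation}
That is,
\begin{equation} \label{eq:strict}
P(K) \prec P(E') \quad \Longrightarrow \quad \capa(K) \leq \capa(E') .
\end{equation}
By \eqref{eq:tauZ}, the hypothesis holds for each larger ellipsoid $E'$ confocal with $E$, whether $E$ is solid or flat. Letting $E'$ shrink to $E$ proves $\capa(K) \leq \capa(E)$.

\subsection*{Proof of the equality statement}
If $K$ is essentially a translate of $E$ then the capacities agree. Conversely, suppose $\tau(K)=\tau(E)$, and call this number $t_0$. Translate the centroid of $K$ to the origin.

First we show that a distant equipotential of $K$ is an ellipsoid. Letting $E'$ shrink to $E$ in \eqref{eq:chain}, we find $t_j \to t_0$ and $f_j(t_j)/t_j \to 1$. Since $f_j(t)/t$ is nonincreasing and at most $1$, we get $f_j(t) \to t$ for each $t<t_0$.

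Let $u$ be the potential of $K$. For small $t$, the set $K_t=\{ u \geq t \}$ is a smooth star-shaped body with potential $\min(u,t)$. So $f(t)=\Psi(P(K_t)^{-1})$ is continuous for small $t$, and Proposition~\ref{pr:concave} applies to it. The potentials of the $K^j$ converge to $u$ uniformly outside a large ball, and have a positive lower bound inside it. Hence for small $t$, for $\e>0$, and for large $j$,
\[
K_{t+\e} \subset (K^j)_t \subset K_{t-\e} , \qquad f(t-\e) \leq f_j(t) \leq f(t+\e) .
\]
Therefore $f(t)=t$ for small $t$. By the proposition, some $K_t$ is an ellipsoid $E(Y)$.

Now we continue inward. Let $Y_*=Y-y_{\min}I$, where $y_{\min}$ is the least eigenvalue of $Y$, and let $E_*$ be the image of the closed unit ball under $Y_*^{1/2}$. The function
\[
u_*(x) = \tau(Y_*+\lambda I) , \qquad \text{where } \lambda>0 \text{ and } x \cdot (Y_*+\lambda I)^{-1} x = 1 ,
\]
is harmonic off $E_*$ and equals $u$ near infinity. The open set $G=\{ x \notin E_* : u_*(x)<t_0 \}$ is the exterior of a member of the confocal family, and so is connected.

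On the unbounded component $G_0$ of $G \setminus K$ we have $u=u_*$ by analyticity. Each point of $G \cap \partial G_0$ belongs to $K$ and satisfies $u \leq u_*<t_0$, by lower semicontinuity of $u$. Such points form a relatively closed polar set, which cannot disconnect $G$. Hence $u=u_*$ almost everywhere in $G$, and then everywhere in $G$ because $u$ is superharmonic.

If $\sup u_*<t_0$ then $G$ has full measure and $\sup u<t_0$, which is false. Thus $G$ is the complement of a solid or flat ellipsoid $E''$ with $\tau(E'')=t_0$. The equilibrium measure of $K$ is carried by $E''$, since $u$ is harmonic in $G$, and it has the minimal energy for that set. By uniqueness, $K$ is essentially $E''$. Then $P(E'')=P(K)$, and so $E''$ is a translate of $E$.

\section{\bf Proofs of Theorems~\ref{th:ball} and \ref{th:flat} and the corollaries}

\subsection*{Proof of Theorem~\ref{th:ball}}
Let $P=P(K)$ and $\bar p=\tr P/n$. For $0<\theta \leq 1$, let $E_\theta$ be the solid ellipsoid with tensor $(1-\theta)P+\theta \bar p I$. In particular, $E_1$ is a ball of radius $\bar p^{1/n}$. Applying \eqref{eq:strict} to the dilate $(1-\theta)^{1/n}K$ gives
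\[
(1-\theta)^{1/n} \capa(K) \leq \capa(E_\theta) .
\]
By Lemma~\ref{le:average} the right side increases with $\theta$, strictly unless $P=\bar p I$. Letting $\theta \to 0$ yields $\capa(K) \leq \bar p^{1/n}$.

Equality forces $P=\bar p I$, so that the equivalent ellipsoid is a ball, and then Theorem~\ref{th:ellipsoid} shows $K$ is essentially a ball. The converse is clear.

\subsection*{Proof of Theorem~\ref{th:flat}}
Since $P(K)e_n=0$, the equivalent ellipsoid $E$ is flat and may be taken in $\R^{n-1}$. Let $D' \subset \R^{n-1}$ be a ball with $\tr P(D')=\tr P(K)$. Theorem~\ref{th:ellipsoid} and Lemma~\ref{le:average} with $m=n-1$ give
\[
\capa(D) = \capa(K) \leq \capa(E) \leq \capa(D') .
\]
So $D'$ is at least as large as $D$, which is the desired inequality. Equality holds exactly when $E$ is a flat ball and $K$ is essentially a translate of it.

\subsection*{Proof of Corollary~\ref{co:aperture}}
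By \eqref{eq:tauZ}, the unit disk in $\R^3$ has capacity $2/\pi$, and its tensor has eigenvalues $4/3\pi, 4/3\pi, 0$. The first inequality is therefore Theorem~\ref{th:flat} with $n=3$. The second is the theorem of P\'olya and Szeg\H{o} \cite{PS51} that the disk has the least capacity among plates of given area. The equality statement follows from the one in Theorem~\ref{th:flat}.

\subsection*{Proof of Corollary~\ref{co:suita}}
Under exhaustion of $\Omega$, the function $R$ converges locally uniformly with all derivatives. So we may assume $\Omega$ is smoothly bounded, and by translation we may work at the point $0 \in \Omega$. Invert $\Rn \setminus \Omega$ in the unit sphere and adjoin the origin, obtaining a smooth body $K$. Write $c$ for its centroid, $P$ for its tensor, and $\kappa=\capa(K)^{n-2}$.

The Kelvin transform $|z|^{2-n} R(z/|z|^2,y)$ is harmonic for $z \notin K$ and vanishes at infinity. Its boundary values are
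\[
(1-2y \cdot z+|y|^2|z|^2)^{(2-n)/2} = 1+(n-2) \, y \cdot z+O(|y|^2) .
\]
At $y=0$ it therefore equals $u/\tau(K)$, and its $y$-gradient equals $(n-2)(\phi+cu/\tau(K))$, where $\phi$ is the harmonic extension of $z-c$. Expanding these functions at infinity and transforming back, we find
\begin{align*}
R(x,0) & = \kappa \big( 1+(n-2) \, c \cdot x \big) + O(|x|^2) , \\
\nabla_y R(x,0) & = (n-2) \big( Px + R(x,0) \, c \big) + O(|x|^2) .
\end{align*}
Now $U(x)=R(x,x)^{1/2}$, and $R$ is symmetric and harmonic in each variable. Hence at the origin
\[
\Delta U = R^{-1/2} \Big( \sum_j \partial_{x_j} \partial_{y_j} R - \frac{|\nabla_x R|^2}{R} \Big) = (n-2) \kappa^{-1/2} \tr P .
\]
Theorem~\ref{th:ball} says $\tr P \geq n \kappa^{n/(n-2)}$, and $U(0)=\kappa^{1/2}$. This proves the inequality. The curvature statement follows because the metric $U^{4/(n-2)}|dx|^2$ has scalar curvature $-4(n-1)(n-2)^{-1} U^{-(n+2)/(n-2)} \Delta U$.

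\appendix

\section{\bf Background on capacity and polarization} \label{sec:background}

\subsection*{Equilibrium potentials}
The potential $u$ is superharmonic and satisfies $u \leq \tau(K)$, with equality on $K$ apart from a polar set. Along a decreasing sequence of compact sets whose intersection has positive capacity, the capacities converge and the equilibrium measures converge weakly. A relatively closed polar set does not disconnect a domain. See \cite{AG01,L72}.

\subsection*{Properties of the polarization tensor}
Continuity of $P$ along decreasing sequences of compact sets is immediate from the definition. The infimum there equals the minimum over functions in $\dot H^1(\Rn)$ for which $\varphi-\xi \cdot x$ is quasi-everywhere constant on $K$; see \cite[Section 9.1]{AH96}. Thus $P$ is unchanged by adding a polar set or filling a cavity. Moreover, $P\xi=0$ exactly when $\xi \cdot x$ is quasi-everywhere constant on $K$. A plane of codimension $2$ is polar, so $P$ has rank at least $n-1$ if the capacity is positive.

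Suppose $K$ is regular for the Dirichlet problem and has centroid at the origin. Let $\phi_i$ equal $x_i$ on $K$, be harmonic off $K$, and vanish at infinity. Write $-\Delta \phi_i=\sigma \rho_i$. By reciprocity, the total mass of $\rho_i$ is a multiple of $\int x_i \, d\mu=0$. This is the optimality condition for the free constant, so $\xi \cdot \phi$ is the minimizer. Consequently
\[
P_{ij} = \frac{1}{\sigma} \int_\Rn \nabla \phi_i \cdot \nabla \phi_j \, dx = \int_K y_j \, d\rho_i(y) ,
\]
and expanding the Newtonian kernel at infinity gives \eqref{eq:dipole}.

\subsection*{Formulas for ellipsoids}
Let $Y$ be an $n \times n$ positive diagonal matrix. For $x \notin E(Y)$, define $\lambda>0$ by $x \cdot (Y+\lambda I)^{-1}x=1$. Separation in ellipsoidal coordinates gives
\[
u(x) = \tau(Y+\lambda I) , \qquad \phi_i(x) = x_i \, \frac{Z_i(Y+\lambda I)}{Z_i(Y)} .
\]
See \cite[Chapter VII]{K29} for $n=3$; the calculation is the same in every dimension. Since $Z_i(Y+\lambda I) \sim |x|^{-n}$ at infinity, we get $P(E(Y))=Z(Y)^{-1}$. The formulas for flat ellipsoids follow by letting $y_n \to 0$.

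\subsection*{Converse of Newton's theorem}
Let $L \subset \Rn$ be a connected smooth body with connected complement. If $\int_L |x-y|^{2-n} \, dy$ agrees on $L$ with a quadratic polynomial, then $L$ is an ellipsoid. This theorem is due to Dive and Nikliborc for $n=3$, and to DiBenedetto and Friedman \cite{DF86} in general. We use it only for the equality statements.

\end{document}
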